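\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\title[Resonance in the Ambrosetti--Malchiodi--Ni conjecture]{On the Ambrosetti--Malchiodi--Ni conjecture at resonance: existence for all small $\e$ and a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\bf Abstract}\end{center}
We consider positive solutions of $-\e^2\Delta_gu+Vu=u^p$ concentrating along a non-degenerate stationary submanifold $K$ of a weighted volume. Such solutions are known to exist when $\e$ avoids certain resonant values. For a closed curve $K$ we prove existence for \emph{all} small $\e$, unless a formal power series attached to $(K,V)$ vanishes identically. Its first coefficient is explicit. The criterion is sharp: if the series vanishes, a perturbation of $V$ which is flat along $K$ destroys the solutions along a sequence $\e_j\to0$. This happens for a circle in $\R^n$, for every $n\ge2$. For $K$ of any dimension, the exceptional values of $\e$ below $t$ have measure smaller than any power of $t$.

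\tableofcontents

\section{Introduction and main results}

This paper is concerned with the problem
\begin{equation}\label{eq}
-\e^2\Delta_gu+V(z)u=u^p,\qquad u>0\quad\text{on }M,
\end{equation}
where $(M,g)$ is a closed $n$-dimensional Riemannian manifold or $\R^n$, and $V$ is smooth with $0<V_1\le V\le V_2$. Throughout, $K\subset M$ is a closed connected embedded submanifold of dimension $1\le k\le n-1$, and
\[
N=n-k,\qquad p>1,\qquad (N-2)p<N+2,\qquad \sigma=\frac{p+1}{p-1}-\frac N2>0 .
\]
We assume that $K$ is \emph{stationary and non-degenerate} for $\int_KV^\sigma$.

Ambrosetti, Malchiodi and Ni \cite{AMN} found solutions concentrating on spheres when $V$ is radial. They conjectured that concentration occurs along any such $K$, at least for a sequence $\e_j\to0$. This was proved by del Pino, Kowalczyk and Wei \cite{DKW} for $n=2$, by Mahmoudi, Malchiodi and Montenegro \cite{MMM} for curves, and by Wang, Wei and Yang \cite{WWY} for hypersurfaces. Mahmoudi, Subiabre S\'anchez and Yao \cite{MSY} settled all dimensions. Their solutions exist for a sequence $\e=\e_j\to0$ and satisfy
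\begin{equation}\label{conc}
u_\e(z)\le C\exp\big(-c\,\dist(z,K)/\e\big).
\end{equation}

All these non-symmetric constructions, as well as the recent ones for mass-constrained problems \cite{DWY}, keep $\e$ away from resonances. The ground state $w$ of $-\Delta w+w=w^p$ in $\R^N$ has an unstable direction, and this makes eigenvalues of the linearized operator cross zero infinitely often as $\e\to0$. To our knowledge it has remained open whether the restriction on $\e$ belongs to the problem or to the method. We answer this question for curves.

For $z\in K$ put $w_z(\xi)=V(z)^{1/(p-1)}w(V(z)^{1/2}\xi)$, where $\xi$ is normal to $K$.

\begin{definition}
A family $(u_\e)$ of solutions of \eqref{eq}, indexed by a set accumulating at $0$, is a \emph{layer} if \eqref{conc} holds and, whenever $K\ni z_\e\to z$, every limit of $u_\e(\exp_{z_\e}(\e\,\cdot))$ is a translate of $w_z$, independent of the tangential variables. A layer is \emph{regular} if the formal solution $w_z+\sum_j\e^jv_j$ of Lemma \ref{formal} is its asymptotic expansion in $L^\infty$.
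\end{definition}

Our first result strengthens the theorem of \cite{MSY} in its whole range.

\begin{theorem}\label{A}
There is a set $\mathcal B\subset(0,1)$, with $|\mathcal B\cap(0,t)|=O(t^m)$ for every $m$, such that \eqref{eq} has a regular layer defined for all $\e\in(0,1)\setminus\mathcal B$.
\end{theorem}

The main issue is whether $\mathcal B$ can be removed. Let $k=1$. In Section 3 we attach to the Taylor series of $g$ and $V$ along $K$ a formal power series
\[
\Theta(I,\e)=\omega_0\int_KV^{1/2}+\tau I+O(I^2+\e^2).
\]
A wave of action $I$ carried by the layer gains the phase $\Theta(I,\e)/\e$ in one turn around $K$. The \emph{twist} $\tau$ is
\begin{equation}\label{tau}
\tau=\omega_1\int_KV^{1-\sigma}+\frac{\omega_0^2}{\varrho_0}\int_K\cX\cdot\cJ^{-1}\cX,\qquad \cX=\Big(\frac1{2\sigma}-1\Big)V^{1/2}H .
\end{equation}
Here $H$ is the curvature vector of $K$ and $\cJ$ is the Jacobi operator of $\int V^\sigma$. The constants $\varrho_0,\omega_0,\omega_1$ depend only on $N$ and $p$; see Section 3.1. For curves, $\sigma=\frac12$ means $p=\frac{n+2}{n-2}$.

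\begin{theorem}\label{B}
Let $k=1$ and $\partial_I\Theta\not\equiv0$, for instance $\tau\ne0$. Then \eqref{eq} has a regular layer defined for all sufficiently small $\e>0$.
\end{theorem}

\begin{theorem}\label{C}
Let $k=1$ and $\partial_I\Theta\equiv0$. There are a smooth potential $\widetilde V$, arbitrarily $C^\infty$-close to $V$ and with the same Taylor series along $K$, and a sequence $\e_j\to0$, such that \eqref{eq} with potential $\widetilde V$ has no regular layer along any subsequence of $(\e_j)$. If $H$ vanishes nowhere and $\sigma\neq\frac12$, it has no layer at all along any subsequence.
\end{theorem}

The second alternative does occur, so the theorems of \cite{DKW} and \cite{MSY} do not extend to all small $\e$ in general.

\begin{theorem}\label{D}
Let $N\ge1$ and $\sigma\ne\frac12$.
\begin{enumerate}
\item[(i)] There are a potential on $\R^{N+1}$, for which the unit circle $K$ is stationary and non-degenerate, and a sequence $\e_j\to0$, such that \eqref{eq} has no layer along any subsequence.
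\item[(ii)] If $N=1$ and $p=3$, no subsequence in {\rm(i)} carries any family of positive solutions satisfying \eqref{conc}.
\item[(iii)] For every $k\ge1$ there is an example, on a flat torus of dimension $N+k$, in which the set $\mathcal B$ of Theorem \ref{A} must accumulate at $0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Suppose $H\not\equiv0$ and $\sigma\ne\frac12$. The first condition holds for every closed curve in $\R^n$. Then $\tau\ne0$ is an open and dense condition among the admissible potentials. Indeed, a change in the normal Hessian of $V$ replaces $\cJ$ by $\cJ+\theta$, and $\int\cX\cdot(\cJ+\theta)^{-1}\cX$ has negative derivative in $\theta$.
\end{remark}

\begin{remark}
Part (ii) of Theorem \ref{D} uses the classification theorem in the recent preprint \cite{Cl}, recalled in Section 5.3. Nothing else depends on it. For other $(n,p)$ we do not exclude concentrating solutions with a different profile. For $k\ge2$ we do not decide whether layers which are not regular exist for all small $\e$.
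\end{remark}

The proof of Theorem \ref{A} follows a known route. Monotonicity of the small eigenvalues was exploited by Malchiodi and Montenegro \cite{MM} and by Mahmoudi and Malchiodi \cite{MaM}. A measure estimate of the same kind was obtained for thin tubes by Pacard, Pacella and Sciunzi \cite{PPS}.

The main contribution is in Theorems \ref{B}--\ref{D}, where the resonant mode is treated nonlinearly. It generates the periodic solutions of Dancer \cite{Da}. We modulate these along $K$ using Whitham's averaged Lagrangian \cite{Wh} and a Birkhoff normal form, with arclength as time in the manner of spatial dynamics \cite{Mi}. Every solution near the layer is then shown to be close to one such wave, whose phase must close up. Our a priori bounds rest on Hamiltonian and balancing identities, for which see \cite{Gui,DWY}.

Section 2 fixes the geometric notation, and Section 3 constructs the approximate solutions and the series $\Theta$. Section 4 contains the reduction and the existence theorems. Section 5 is devoted to non-existence.

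\section{Geometric background}

\subsection{The weighted functionals}
Let $\mathcal E_\theta(K')=\int_{K'}V^\theta$, and let $H$ be the mean curvature vector of $K$. The $L^2$-gradient of $\mathcal E_\theta$ at $K$ is $V^\theta(\theta V^{-1}\nabla^NV-H)$. So stationarity reads
\begin{equation}\label{stat}
\sigma\nabla^NV=VH,
\end{equation}
and $\cX$ is the gradient of $\mathcal E_{1/2}$. The operator $\cJ$ represents the Hessian of $\mathcal E_\sigma$ on normal fields. Non-degeneracy means that it is invertible.

\subsection{Fermi coordinates}
Points near $K$ are written $(z,x)$, with $z\in K$ and $x$ normal, and $\xi=x/\e$. We set
\[
S(u)=-\e^2\Delta_gu+Vu-u_+^p,\qquad \|\cdot\|=\|\cdot\|_{L^\infty(M)},\qquad \nu=\min(1,p-1).
\]
On bounded sets, $\|S'(u)-S'(v)\|\le C\|u-v\|^\nu$. A bounded nonzero solution of $S(u)=0$ is positive. If $u$ is bounded and $u_+^{p-1}\le V_1/2$ where $\dist(\cdot,K)\ge R\e$, the maximum principle gives
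\begin{equation}\label{decay}
|u|\le C\big(e^{-c\dist(\cdot,K)/\e}+\|S(u)\|\big).
\end{equation}

When $k=1$, let $s$ be arclength, $\ell$ the length of $K$, and $y=s/\e$. Dots and primes denote $d/dy$ and $d/ds$. We use a parallel orthonormal normal frame along the universal cover of $K$. ``Periodic'' always means invariant under $s\mapsto s+\ell$ combined with the holonomy. Then
\[
\sqrt g=1-H\cdot x+O(|x|^2),\qquad g^{yy}=1+2H\cdot x+O(|x|^2),
\]
and the other coefficients are Euclidean up to $O(|x|^2)$. In the variables $(y,\xi)$ the Lagrangian is
\[
\cL=\sqrt g\,\Big(\tfrac12g^{\alpha\beta}u_\alpha u_\beta+\tfrac12Vu^2-\tfrac1{p+1}u^{p+1}\Big),
\]
with coefficients evaluated at $(s,x)$. For a solution, the tensor $T^\alpha_\beta=\cL\delta^\alpha_\beta-\cL_{u_\alpha}u_\beta$ satisfies
\begin{equation}\label{stress}
\partial_\alpha T^\alpha_y=\e\cL_s,\qquad \partial_\alpha T^\alpha_i=\e\cL_{x_i},
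\end{equation}
where the derivatives on the right fall on the coefficients only.

\section{Construction of approximate solutions}

\subsection{Facts on the limit equation}
We use the following classical facts; see \cite[Proposition 3.1]{MSY} and its references. The positive decaying solution $w$ is radial, unique up to translation, and asymptotic to a multiple of $|\xi|^{(1-N)/2}e^{-|\xi|}$. The operator $L_0=-\Delta+1-pw^{p-1}$ has kernel spanned by the $\partial_iw$. It has one negative eigenvalue $-\omega_0^2$, with eigenfunction $Z>0$, $\int Z^2=1$, and it is coercive on the orthogonal complement of these functions. By Pohozaev's identity, the energy of $w$ is $\varrho_0=\int(\partial_1w)^2$, and $\frac12\int w^2=\sigma\varrho_0$. With $h=p(p-1)w^{p-2}Z^2$ we define
\begin{equation}\label{om1}
8\omega_0^2\,\omega_1=2\int hL_0^{-1}h+\int h(L_0+4\omega_0^2)^{-1}h+p(p-1)(p-2)\int w^{p-3}Z^4 .
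\end{equation}

For $z\in K$ let $\mu=V(z)^{1/2}$, $\omega=\omega_0\mu$ and $L_z=-\Delta+V(z)-pw_z^{p-1}$. Let $Z_z>0$ satisfy $L_zZ_z=-\omega^2Z_z$ and $\int Z_z^2=2/\omega$.

Let $\mathcal S$ be the class of smooth functions $v(z,\zeta)$ all of whose derivatives are $O(e^{-\gamma\mu|\zeta|})$ for every $\gamma<1$. It is preserved by multiplication by polynomials and by the inverses of $L_z+j^2\omega^2$, $j\in\mathbb Z$, off their kernels. It also contains $w_z^{p-j}v_1\cdots v_j$ whenever $v_1,\dots,v_j\in\mathcal S$. So $S$ acts on formal series with coefficients in $\mathcal S$ and leading term $w_z$.

Fix a cutoff $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, whose positive powers are all smooth. To \emph{truncate} such a series, we keep its terms of degree at most $J$ and multiply by $\chi(|\zeta|/(J|\log\e|))$. Suppose the formal variables take values $O(\e^{1/6})$. Taking $\gamma$ near $1$, we see that the polynomial part lies between $w_z/2$ and $2w_z$ on the support of the cutoff. Taylor's formula then shows that a truncated formal solution has error at most $\e^m$, if $J\ge J(m)$ and $\e$ is small. In what follows $m$ is large, $J\ge J(m)$, and constants may depend on both.

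\subsection{The formal solution}

\begin{lemma}\label{formal}
There is a unique formal solution $w_z(\xi)+\sum_{j\ge1}\e^jv_j(z,\xi)$ with $v_j\in\mathcal S$. Let $W$ be its truncation and $L=S'(W)$. For every normal field $\Xi$ there is a function $F_\Xi$ such that, in $L^2(\e^{-N}dvol)$, $\|F_\Xi\|_2\le C\|\Xi\|_{H^2}$ and
\begin{equation}\label{test}
\|LF_\Xi+\e^2V^{-\sigma}\cJ\Xi\cdot\nabla w_z\|_2\le C\big(\e^3\|\Xi\|_{H^3}+\e^4\|\Xi\|_{H^4}\big).
\end{equation}
\end{lemma}

\begin{proof}
Given a normal field $\Phi$, invert $L_z$ order by order. This gives a unique series $W^\Phi=w_z(\xi-\Phi)+\sum\e^jv_j^\Phi$, with $v_j^\Phi\perp\nabla w_z(\cdot-\Phi)$, such that
\[
S(W^\Phi)=-V^{-\sigma}\sum_j\e^j\mathcal N_j(\Phi)\cdot\nabla w_z(\xi-\Phi).
\]
Each tangential derivative carries a factor $\e$, so $v_j^\Phi$ and $\mathcal N_j$ involve at most $j$ derivatives of $\Phi$. The computation in \cite[Sections 3.2.1--3.2.2]{MSY} shows that $\mathcal N_1=0$ and $\mathcal N_2(\Phi)=\cJ\Phi$.

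Every formal solution with leading term $w_z(\xi)$ equals $W^\Phi$ for a series $\Phi=\sum_{j\ge1}\e^j\Phi_j$. The equation at order $\e^{j+2}$ prescribes $\cJ\Phi_j$ in terms of the earlier coefficients. This gives existence and uniqueness.

To obtain $F_\Xi$, differentiate $w_z(\xi-\Phi)+\e v_1^\Phi+\e^2v_2^\Phi$ in the direction $\Xi$ at $\Phi=\e\Phi_1+\e^2\Phi_2$, and cut off at a fixed distance from $K$. Differentiating the displayed identity and counting derivatives gives \eqref{test}.
\end{proof}

\subsection{A normal form along a curve}
Let $k=1$. We introduce a displacement $q\in\R^N$, a slope $P\in\R^N$ and an amplitude $a\in\mathbb C$. We write $I=|a|^2$ and $\zeta=\xi-q/\e$. The rotations $a\mapsto e^{it}a$ have generator $\partial_t$, and $\langle\cdot\rangle$ is the average over them. We look for solutions $U(s,\zeta;\e,q,P,a)$ along orbits of
\begin{equation}\label{ode}
\dot q=\e P,\qquad \dot P=\e\,G(s,q,P,I,\e),\qquad \dot a=i\,\Omega(s,q,P,I,\e)\,a .
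\end{equation}
In other words, we substitute $x=q+\e\zeta$, $\nabla_\xi=\nabla_\zeta$ and $\partial_y=D-P\cdot\nabla_\zeta$, where
\[
D=\e\partial_s+\e P\cdot\partial_q+\e G\cdot\partial_P+\Omega\,\partial_t .
\]

\begin{proposition}\label{nf}
There are real periodic formal series $U,G,\Omega$ in $(\e,q,P,a,\bar a)$, the coefficients of $U$ lying in $\mathcal S$, such that $S(U)=0$ and:
\begin{enumerate}
\item[(i)] $U=w_s+(\re a)Z_s$, up to terms linear in $(\e,q)$ and terms of higher degree. The constant terms of $G$ and $\Omega$ are $0$ and $\omega(s)$.
\item[(ii)] $\langle\int U_t\,\cL_{u_y}\,d\zeta\rangle=I$.
\item[(iii)] $G$, $\Omega$ and $\cR:=\langle\int\cL\,d\zeta\rangle-\Omega I$ are even in $\e$.
\end{enumerate}
\end{proposition}

\begin{proof}
At first we allow $\dot P=\hat G$ and $\dot a=i\hat\Omega a$, where $\hat G$ and $\hat\Omega$ depend on $a$ only through $I$, and $\hat\Omega$ may be complex. Subscripts denote homogeneous parts. Take $\hat\Omega_0=\omega$ and $\hat G_0=\hat G_1=0$. In degree one the equation is
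\[
(L_s-\omega^2\partial_t^2)U_1=-\e H\cdot\nabla w_s-\nabla^NV\cdot(q+\e\zeta)\,w_s .
\]
The right side is orthogonal to $\nabla w_s$, by \eqref{stat}. Let $U_1$ be the sum of $(\re a)Z_s$ and the $a$-independent solution orthogonal to $\nabla w_s$. In degree $d\ge2$ the equation is
\[
(L_s-\omega^2\partial_t^2)U_d+\hat G_d\cdot\nabla w_s+2\omega\re(\hat\Omega_{d-1}a)Z_s=\text{known terms}.
\]
On the $j$-th harmonic in $t$ the operator is $L_s+j^2\omega^2$. Its kernel is spanned by $\nabla w_s$ if $j=0$ and by $Z_s$ if $|j|=1$, and is trivial otherwise. So there is a unique solution $(U_d,\hat G_d,\hat\Omega_{d-1})$ with $U_d$ orthogonal to these kernels. By uniqueness it is periodic.

The substitution $(\e,\zeta,a)\mapsto(-\e,-\zeta,\bar a)$ fixes $x$ and reverses $\partial_t$ and $\nabla_\zeta$. It also reverses $\partial_y$, provided $\hat G,\hat\Omega$ are replaced by $-\hat G(-\e),\overline{\hat\Omega(-\e)}$. It therefore preserves the equation and the normalization. By uniqueness $U$ is invariant, $\hat G=\e G$ with $G$ even in $\e$, and $\re\hat\Omega$ is even.

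Let $\mathcal I$ be the left side of (ii). The derivation $\partial_t$ commutes with $\partial_y$ and $\nabla_\zeta$ and annihilates the coefficients. Hence $\partial_t\cL=\partial_\alpha(U_t\cL_{u_\alpha})$, and averaging gives $D\mathcal I=0$. The series $\mathcal I$ is rotation invariant, even in $\e$, and vanishes at $a=0$. By the normalization of $Z_s$ it equals $|a|^2(1+\cdots)$. Take $a(\mathcal I/|a|^2)^{1/2}$ as the new amplitude. Then (ii) holds, and $D|a|^2=0$ forces the new $\hat\Omega$ to be real.
\end{proof}

\subsection{The phase}

\begin{proposition}\label{phase}
The linearization at $0$ of the equation $q''=G(s,q,q',I,\e)$ is $\cJ q=0$. The equation has a unique periodic formal solution
\[
q=Iq_1+O(I^2+\e^2),\qquad q_1=\omega_0\varrho_0^{-1}\cJ^{-1}\cX .
\]
Along this solution define $\Theta(I,\e)=\int_0^\ell\Omega\,ds$ and $\mathcal A(I,\e)=\int_0^\ell\cR\,ds$. These series are even in $\e$, $\Theta=-\partial_I\mathcal A$, and $\partial_I\Theta(0,0)$ is given by \eqref{tau}.

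If $V$ is increased near $K$ by a homogeneous polynomial $F(s,x)$ of degree $l\ge3$ in $x$, then $\mathcal A$ is increased by
\begin{equation}\label{jet}
\frac12\int_0^\ell\!\!\int F(s,Iq_1+\e\zeta)\,w_s^2\,d\zeta\,ds+O\big((|I|+|\e|)^{l+1}\big).
\end{equation}
\end{proposition}

\begin{proof}
Put $\mathcal P=-\langle\int\cL_{u_y}\nabla_\zeta U\rangle$. Averaging \eqref{stress} gives
\begin{equation}\label{mom}
\e^{-1}D\mathcal P=\Big\langle\int\cL_x\,d\zeta\Big\rangle .
\end{equation}
Set $\e=0$, so that the coefficients are frozen at $(s,q)$. The expression $\cR$ is then stationary in $U$, by the equation, and in $\Omega$, by (ii). Hence $\partial_P\cR=\mathcal P$ and $\partial_q\cR=\langle\int\cL_x\rangle$. So \eqref{mom} says that $q''=G$ is the Euler--Lagrange equation of $\cR$ when $\e=0$.

We compute this critical value. The frozen problem concerns functions on a flat space with period vector $(2\pi/\Omega)(1,P)$. Let $v$ be the length of $(1,P)$ in the metric $g(s,q)$, let $V=V(s,q)$, and write $\Omega=vV^{1/2}\kappa$. Pass to orthonormal coordinates adapted to the period vector, and scale by $V$. This gives
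\[
\cR=vV^\sigma\varrho(IV^{1/2-\sigma}),
\]
where $\varrho(I)$ is the formal critical value, in $(u,\kappa)$, of
\[
\Big\langle\int\tfrac12\kappa^2u_t^2+\tfrac12|\nabla u|^2+\tfrac12u^2-\tfrac1{p+1}u^{p+1}\Big\rangle-\kappa I .
\]
The recursion used in Proposition \ref{nf} shows that the critical point is unique up to translations in $\zeta$ and $t$. It is the Taylor series of Dancer's branch:
\[
u=w+bZ\cos t+\tfrac{b^2}4\big(L_0^{-1}h+\cos 2t\,(L_0+4\omega_0^2)^{-1}h\big)+\cdots,\qquad I=\tfrac12\omega_0b^2+\cdots .
\]
Projecting the terms of order $b^3$ on $Z\cos t$ gives $\kappa=\omega_0+\omega_1I+\cdots$, with $\omega_1$ as in \eqref{om1}. Since $\varrho'=-\kappa$, at $\e=0$ we have
\[
\int_0^\ell\cR\,ds=\varrho_0\,\mathcal E_\sigma-\omega_0I\,\mathcal E_{1/2}-\tfrac12\omega_1I^2\,\mathcal E_{1-\sigma}+O(I^3),
\]
evaluated on the graph of $q$. This identifies the linearization. It yields the formal solution, the formula for $q_1$, and the coefficient $-\tau/2$ of $I^2$ in $\mathcal A$.

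Now let $\e$ be arbitrary. Regard $\mathcal A$ as a functional of $U(s,t,\zeta)$, $\Omega(s)$ and $q(s)$, with $\partial_y=\e\partial_s+\Omega\partial_t-q'\cdot\nabla_\zeta$. It is stationary in these three arguments, by the equation, by (ii) and by \eqref{mom}. Its derivatives with respect to parameters are therefore the explicit ones. Thus $\partial_I\mathcal A=-\Theta$, and along $V+\theta F$,
\[
\partial_\theta\mathcal A=\frac12\int_0^\ell\Big\langle\int F(s,q+\e\zeta)\,U^2\sqrt g\,d\zeta\Big\rangle ds .
\]
Since $l\ge3$, the field $q_1$ does not depend on $\theta$. Also $\langle U^2\rangle\sqrt g=w_s^2+O(|I|+|\e|)$. Integration in $\theta$ gives \eqref{jet}.
\end{proof}

\subsection{Global approximation}
From now on $G$ and $\Omega$ in \eqref{ode} stand for their Taylor polynomials of degree $J$. For a path $Y(y)=(\Phi,P,a)$, with $q=\e\Phi$, let $u_Y(y,\xi)$ be the truncation of $U$ evaluated along $Y$. If $Y$ solves \eqref{ode} and $|q|+|P|+|a|=O(\e^{1/6})$, then $|S(u_Y)|\le\e^m$.

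By the implicit function theorem, $q''=G$ has a unique small periodic solution $q_I$, smooth in $(I,\e)$. Let $\Omega_I(s)$ be the value of $\Omega$ along it, and let $\Theta^J(I,\e)=\int_0^\ell\Omega_I$. The Taylor series of $\Theta^J$ agrees with $\Theta$ up to an order tending to infinity with $J$. Let $j_\e$ be an integer nearest to $\Theta^J(0,\e)/2\pi\e$, and define the \emph{detuning}
\[
\lambda(I)=\ell^{-1}\big(2\pi\e j_\e-\Theta^J(I,\e)\big),\qquad\text{so that }|\lambda(0)|\le\pi\e/\ell .
\]
For $|a|\le2\e^{1/6}$ and $I=|a|^2$, the path
\[
\Big(q_I/\e,\ q_I',\ a\exp i\!\int_0^y\big(\Omega_I+\lambda(I)\big)dy\Big)
\]
is periodic. It defines a smooth function $W_a$ on $M$.

The derivatives of $W_a$ of order $j\le2$ in $a$ are $O(\e^{-j})$, in $C^2$ of the scaled variables. By the uniqueness in Lemma \ref{formal}, $W_0$ agrees with $W$ to an arbitrarily high order when $J$ is large. Along the path, $D$ is replaced by $D+\lambda\partial_t$. So, if $a(y)$ denotes the last component of the path,
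\begin{equation}\label{err}
S(W_a)=\lambda(I)\big(2\omega\re a(y)\,Z_s+o(|a|)\big)+O(\e^m).
\end{equation}

\section{The reduction and the proofs of Theorems \ref{A} and \ref{B}}

Since $W$ has compact support, $L=S'(W)$ is Fredholm of index zero on $L^\infty$. Suppose $\|\phi\|\le\e^{-d}\|L\phi\|$ for all $\phi$, and let $m$ be large in terms of $d$. Then the contraction principle gives a solution with $\|u-W\|\le\e^d$. It satisfies \eqref{conc}, by \eqref{decay}. The same applies to $W_0$.

\subsection{Proof of Theorem \ref{A}}

\begin{lemma}\label{mono}
If $L\phi=\Lambda\phi$ with $|\Lambda|\le\e^3$ and $\|\phi\|_2=1$, then $\e\,(\partial_\e L\,\phi,\phi)_2\ge c>0$.
\end{lemma}

\begin{proof}
By Agmon's estimate, $\phi$ and its scaled derivatives up to order two decay exponentially in $\xi$, in the $L^2$ sense. After a cutoff we may regard $\phi$ as a function on the normal bundle. It satisfies $(-\e^2\Delta_K+L_z)\phi=O(\e)$ in $L^2$, where $\Delta_K$ is the horizontal Laplacian. Decompose orthogonally on each fibre:
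\[
\phi=eZ_z+\Psi\cdot\nabla w_z+\phi^\perp .
\]
The three projections commute with $\e^2\Delta_K$ up to $O(\e)$. Hence $\phi^\perp=O(\e)$ in the scaled $H^1$ norm, and in $L^2(K)$
\[
\e^2\Delta_Ke+\omega^2e=O(\e),\qquad \e^2\Delta_K\Psi=O(\e).
\]

Let $\Psi_0$ be the spectral projection of $\Psi$ on the eigenvalues of $-\Delta_K$ below $\e^{-3/2}$. Then $\|\Psi-\Psi_0\|_2=O(\e^{1/2})$. Take $\Xi=\cJ^{-1}\Psi_0$. The right side of \eqref{test} is then $O(\e^{9/4})\|\Psi_0\|_2$. Testing $L\phi=\Lambda\phi$ against $F_\Xi$ gives $\|\Psi_0\|_2=O(\e^{1/4})$. So $\phi=eZ_z+o(1)$ in the scaled $H^1$ norm.

Finally, $\e\partial_\e L=-2\e^2\Delta_g+\xi\cdot\nabla(pw_z^{p-1})+o(1)$, and scaling in $\xi$ gives
\[
2\int|\nabla Z_z|^2+\int\xi\cdot\nabla(pw_z^{p-1})Z_z^2=0 .
\]
Only the tangential gradient remains. Thus $\e(\partial_\e L\,\phi,\phi)_2=2\|\omega\,eZ_z\|_2^2+o(1)\ge c$.
\end{proof}

Fix $d\ge4$ and let $\e\in[t/2,t]$. Let $\mathbf 1$ be the indicator function of a fixed tube around $K$. Then $L\ge-\frac{t^2}4\Delta_g+V_1-C\mathbf 1$, so at most $Ct^{-n}$ min-max values $\Lambda_i(\e)$ of $L$ ever lie below $V_1/2$. Each $\Lambda_i$ is Lipschitz. Where it is an eigenvalue and is differentiable, its derivative is $(\partial_\e L\,\phi,\phi)_2$ for some unit eigenfunction $\phi$. By Lemma \ref{mono}, the set $\{|\Lambda_i|<t^d\}$ is an interval of length at most $Ct^{d+1}$.

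Thus $\|L^{-1}\|_{L^2\to L^2}\le\e^{-d}$ outside a set $\mathcal B_d$ with $|\mathcal B_d\cap(0,t)|\le Ct^{d+1-n}$. Since $W$ has compact support, local elliptic estimates turn this into the bound $\e^{-d-n}$ on $L^\infty$. Hence there is a solution within $\e^d$ of $W$.

Choose $t_d\downarrow0$ fast enough and use these solutions for $\e\in(t_{d+1},t_d]\setminus\mathcal B_d$. They form a regular layer, and the remaining set $\mathcal B$ has the stated size. \qed

\subsection{Reduction to the normal form}
Let $k=1$, and let $\mathcal C_{y_0}=\{|y-y_0|\le1,\ |\xi|\le\e^{-1/2}\}$.

\begin{lemma}\label{blow}
Let $\e\to0$ along a sequence, let $\e y_\e\to s$, and translate $y_\e$ to $0$. Suppose that for each fixed $T$ and all small $\e$ we have, uniformly on $\{|y|\le T,\ |\xi|\le2\e^{-1/2}\}$,
\[
|\phi_\e|\le C(1+|y|)^2,\qquad (-\e^2\Delta_g+V-c_\e)\phi_\e=o(1),\qquad c_\e=pw_s^{p-1}(\xi-\Phi_0)+o(1),
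\]
with $C$ independent of $T$. Then a subsequence converges in $C^1(\mathcal C_0)$ to a function
\begin{equation}\label{ker}
(b_0+b_1y)\cdot\nabla w_s(\xi-\Phi_0)+\re(be^{i\omega y})Z_s(\xi-\Phi_0).
\end{equation}
\end{lemma}

\begin{proof}
Limits taken around points with $|\xi|\to\infty$ are polynomially bounded solutions of $-\Delta\phi+V(s)\phi=0$, so they vanish. It remains to identify the local limit $\phi$. After a translation it solves $\phi_{yy}=L_s\phi$.

By comparison, $|\phi|\le C_ce^{-c|\xi|}\cosh cy$ for every small $c>0$. Let $f(y)$ be the squared $L^2$ norm of the part of $\phi(y,\cdot)$ orthogonal to $Z_s$ and $\nabla w_s$. As in \cite[Lemma 4.3]{MSY}, coercivity gives $f''\ge c_0f$. Taking $4c^2<c_0$, we get $f=0$. The other components solve constant coefficient ODEs, which gives \eqref{ker}.
\end{proof}

We say that $u$ is \emph{$R$-close} if $|u|\le\e^{1/5}$ outside the union of the cells and, for every $y_0$, there is $|\Phi_0|\le R$ with
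\[
|u-w_{\e y_0}(\xi-\Phi_0)|\le\e^{1/5}\quad\text{on }\mathcal C_{y_0}.
\]
The next proposition is the key to both existence and non-existence.

\begin{proposition}\label{key}
Fix $m\ge3$ and $R$, and let $\e$ be small. Let $u$ be $R$-close with $\|S(u)\|\le\e^3$, and put $r=\|S(u)\|+\e^m$. There is $a\in\mathbb C$, with $|a|\le\min(\e^{1/6},C\|u-W_0\|)$, such that if $|\lambda(|a|^2)|\le4\e/\ell$ then
\begin{equation}\label{shadow}
\|u-W_a\|+|\lambda(|a|^2)\,a|\le C\e^{-2}r .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{decay}, $|u|\le Cr$ outside the cells.

{\bf Step 1: local approximation.} Consider the solutions $Y$ of \eqref{ode} with $|\Phi|\le R+1$ and $|P|+|a|\le\e^{1/6}$ at $y_0$. On bounded intervals, \eqref{ode} is $C^1$-close to the linear system
\[
\dot\Phi=P,\qquad \dot P=0,\qquad \dot a=i\omega a .
\]
So the differential of $Y(y_0)\mapsto u_Y$ tends to an isomorphism onto the space \eqref{ker}. The second derivatives of this map are bounded, and distinct translates of $w_s$ are distinct. Consequently the map is uniformly bi-Lipschitz, for the supremum norm on any part of $\mathcal C_{y_0}$ lying over a unit $y$-interval.

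Let $d(y_0)=\min_Y\|u-u_Y\|_{L^\infty(\mathcal C_{y_0})}$ and $d_*=\sup d$. Then $d_*\le C\e^{1/5}$, so the minimizers lie well inside the allowed range. Minimizers for two centres at distance at most $1$ differ by $O(d_*)$.

We claim that $d_*\le Cr$. Otherwise $r=o(d_*)$ along a sequence. Choose $y_0$ with $d(y_0)\ge d_*/2$, let $Y$ be its minimizer, and put $\phi=(u-u_Y)/d_*$. The limiting linear flow grows at most linearly. Comparing successive minimizers therefore gives $|\phi|\le C(1+|y-y_0|)^2$ on each fixed interval, for small $\e$. By Lemma \ref{blow}, $\phi$ converges on $\mathcal C_{y_0}$ to a function \eqref{ker}. Changing $Y(y_0)$ by $d_*$ times the corresponding vector gives $d(y_0)=o(d_*)$, a contradiction.

{\bf Step 2: going around the curve.} Join the minimizers at equally spaced centres, starting at $y=0$, by a partition of unity. We get a periodic path $Y=(\Phi,P,a(y))$ with $\|u-u_Y\|\le Cr$. In the variables $(\Phi,P,a)$ it solves \eqref{ode} up to $O(r)$. Put $a=a(0)$ and $I=|a|^2$. The function $W_0$ is a competitor in Step 1, so $|a|\le C\|u-W_0\|$.

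As $\Omega$ is real, $|a(y)|=|a|+O(r/\e)$ over one period. Hence
\[
q'=P+O(r),\qquad P'=G(s,q,P,I,\e)+O(r/\e).
\]
This periodic system has an invertible linearization at $0$, and $(q,P)$ is small. Thus $|q-q_I|+|P-q_I'|\le Cr/\e$. It follows that $\dot a=i\Omega_Ia+O(r/\e)$, and
\[
a(y)=a\exp\Big(i\int_0^y\Omega_I\,dy\Big)+O(r\e^{-2}),\qquad 0\le y\le\ell/\e .
\]
Periodicity now gives $|a|\,|e^{-i\ell\lambda(I)/\e}-1|\le Cr\e^{-2}$. If $|\ell\lambda(I)/\e|\le4$, this means $|\lambda(I)a|\le Cr/\e$. Then $Y$ is within $Cr\e^{-2}$ of the path defining $W_a$, and \eqref{shadow} follows.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Fix a large integer $\beta$ and put $\rho=\e^\beta$. Write $\Theta=\sum c_i(\e)I^i$. By hypothesis, some $c_i$ with $i\ge1$ is nonzero. For large $\beta$ the first such term dominates $\Theta(\rho^2,\e)-\Theta(0,\e)$. So there is $d\ge\beta$, independent of $J$, such that for large $J$ and small $\e$
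\begin{equation}\label{twist}
|\lambda(\rho^2)-\lambda(0)|\ge2\e^d .
\end{equation}
Take $m$ large in terms of $d$. Let $L=S'(W_0)$, and for $b\in\mathbb C$ let
\[
E_b=\frac d{dt}\Big|_{t=0}W_{tb}=\re(be^{i\vartheta(y)})Z_s+O(\e|b|),\qquad \dot\vartheta=\omega+o(1).
\]

{\bf A linear estimate.} For every bounded $\phi$ there is $b$ with
\begin{equation}\label{lin}
\|\phi-E_b\|+|\lambda(0)b|\le C\e^{-2}\|L\phi\|+\e^{2d}\|\phi\| .
\end{equation}
To see this we may assume $\|\phi\|=1\ge\|L\phi\|$. Apply Proposition \ref{key} to $u=W_0+t\phi$, where $t=\e^{m/2}$. Here $S(u)=tL\phi+O(t^{1+\nu})$. We get $|a|\le Ct$, and hence
\[
\lambda(|a|^2)=\lambda(0)+O(t^2),\qquad W_a=W_0+E_a+O(t^2\e^{-2}).
\]
Dividing \eqref{shadow} by $t$ gives \eqref{lin} with $b=a/t$.

{\bf Case 1: $|\lambda(0)|\ge\e^d$.} By \eqref{lin}, $\|\phi\|\le C\e^{-d-2}\|L\phi\|$. So there is a solution within $\e^d$ of $W_0$.

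{\bf Case 2: $|\lambda(0)|<\e^d$.} By \eqref{twist}, $|\lambda(\rho^2)|\ge\e^d$. A difference quotient of \eqref{err} with step $\e^{m/2}$ gives $\|LE_b\|\le C\e^d|b|$.

Let $\Pi$ be the orthogonal projection of $L^2(\e^{-N}dvol)$ onto the plane $\{E_b\}$. It is uniformly bounded on $L^\infty$. Since $L$ is symmetric and $E_b$ is supported in $|\xi|\le C|\log\e|$, we have $\|\Pi L\phi\|\le\e^{d-1}\|\phi\|$. If $\Pi\phi=0$, then $|b|\le C\|\phi-E_b\|$ for every $b$. So \eqref{lin} gives
\[
\|\phi\|\le C\e^{-2}\|(1-\Pi)L\phi\|\qquad\text{on }\ker\Pi .
\]

Let $|a|\le\rho$. Then $\|W_a-W_0\|\le C\rho/\e$ and $\|S(W_a)\|\le C\e\rho$. We may assume $(\rho/\e)^\nu\le\e^4$. The contraction principle gives $\phi_a\in\ker\Pi$, continuous in $a$, such that
\[
(1-\Pi)S(W_a+\phi_a)=0,\qquad \|\phi_a\|\le C\e^{-2}\|S(W_a)\| .
\]
Moreover, $\Pi S(W_a+\phi_a)=\Pi S(W_a)+O(\e)\|S(W_a)\|$. On the circle $|a|=\rho$, formula \eqref{err} now yields
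\[
\big(S(W_a+\phi_a),E_a\big)_2=\lambda(\rho^2)\big((2\omega E_a,E_a)_2+o(\rho^2)\big).
\]
This has a fixed sign, because $(E_a,E_a)_2\ge c\rho^2$. By Brouwer's theorem, $\Pi S(W_a+\phi_a)=0$ for some $|a|<\rho$.

In both cases, for every small $\e$, we have found a solution within $C\e^{\beta-1}$ of $W_0$. Letting $\beta\to\infty$ slowly as $\e\to0$ produces a regular layer. \qed

\section{Non-existence at resonance}

\subsection{A priori estimates}
In this subsection $k=1$, $H$ vanishes nowhere, $\sigma\neq\frac12$, and $u=u_\e$ are positive solutions satisfying \eqref{conc}. Integrals in $\xi$ are over a fixed tube $|x|\le\delta_0$, and integrals in $y$ are over one period. Put
\[
\mathcal M=\iint(1+|\xi|^2)(u^2+|\nabla u|^2),\qquad T(y)=\int T^y_y\,d\xi .
\]
Since $\max u\ge V_1^{1/(p-1)}$, we have $c\le\mathcal M\le C/\e$. Boundary terms are exponentially small and will be omitted. By \eqref{stress}, $\dot T=O(\e)$.

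\begin{lemma}\label{vir}
$\iint u_y^2\le C\e\mathcal M\le C$.
\end{lemma}

\begin{proof}
Write $f\simeq g$ if $\int\psi(\e y)(f-g)\,dy=O(\e\mathcal M)$ for each fixed smooth $\psi$ making the integrand periodic. Let $\mathcal P_i=\int T^y_i\,d\xi$. By \eqref{stress} and the symmetry of the stress tensor,
\[
\mathcal P_i\simeq\frac d{dy}\int\xi_iT^y_y\,d\xi\simeq0 .
\]
Also $\dot{\mathcal P}_i=\e\int\cL_{x_i}\,d\xi$, so an integration by parts gives $\int\cL_{x_i}\,d\xi\simeq0$.

Let $A_1,A_2,A_3,A_4,B$ be the $\xi$-integrals of $u_y^2$, $|\nabla_\xi u|^2$, $Vu^2$, $u^{p+1}$ and $\cL$. By Section 2.2 and \eqref{stat},
\[
\int\cL_{x_i}\,d\xi\simeq H_i\Big(\frac{A_3}{2\sigma}-T\Big).
\]
Since $H\ne0$, we get $A_3\simeq2\sigma T$. Multiplying the equation by $u$ and by $\xi\cdot\nabla_\xi u$ gives $A_1+A_2+A_3\simeq A_4$ and $A_2\simeq NB$. Hence
\[
A_4\simeq\frac{2(p+1)}{p-1}B,\qquad A_3\simeq2\sigma B-A_1,\qquad T\simeq B-A_1 .
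\]
Comparing the two expressions for $A_3$, we find $(2\sigma-1)A_1\simeq0$.
\end{proof}

\begin{lemma}\label{close}
A layer is $R$-close for some $R$ and all small $\e$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{T}
T=\varrho_0V^\sigma+O(\e^{1/2}).
\end{equation}
By Lemma \ref{vir}, each $y$-interval of length $\e^{-1/2}$ contains one of length $4$ over which $\iint u_y^2\le C\e^{1/2}$. The function $u_y$ solves the linearized equation up to $O(\e e^{-c|\xi|})$. By Caccioppoli's inequality there is a point $y_1$ at which $u_y$ and $u_{yy}$ are $O(\e^{1/4})$ in $L^2(d\xi)$.

So $u(y_1,\cdot)$ solves the equation of $w_s$ up to $O(\e^{1/4})$, and it is $o(1)$-close to a translate of $w_s$. By non-degeneracy it is within $O(\e^{1/4})$ of a translate in $H^1$. As $w_s$ is a critical point of the energy, \eqref{T} holds at $y_1$. It then holds everywhere, because $\dot T=O(\e)$.

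Now let
\[
\alpha=\sup_{y_0}\min_{\Phi_0}\|u-w_{\e y_0}(\xi-\Phi_0)\|_{L^\infty(\mathcal C_{y_0})}.
\]
For a layer, $\alpha\to0$ and the optimal $\Phi_0$ are bounded. It suffices to prove $\alpha=O(\e^{1/4})$. Suppose instead that $\e^{1/4}=o(\alpha)$ along a sequence. Choose $y_0$ where the minimum is at least $\alpha/2$, and put $\phi=(u-w_{\e y_0}(\xi-\Phi_0))/\alpha$.

Optimal translates in adjacent cells differ by $O(\alpha)$, so $|\phi|\le C(1+|y-y_0|)$. Comparison with $e^{-c|\xi|}\cosh c(y-y_0)$ gives $|\phi|+|\nabla\phi|\le Ce^{-c|\xi|}$ on $\mathcal C_{y_0}$. By Lemma \ref{blow}, $\phi$ tends to a function \eqref{ker}. We have $(b_1,b)\ne0$, since otherwise another translate would be at distance $o(\alpha)$. Expanding $T$ to second order,
\[
T(y_0)-\varrho_0V^\sigma=-\alpha^2\Big(\omega|b|^2+\tfrac12\varrho_0V^\sigma|b_1|^2+o(1)\Big)+O(\e).
\]
This contradicts \eqref{T}.
\end{proof}

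\subsection{Proof of Theorem \ref{C}}
Assume $\partial_I\Theta\equiv0$. Fix a nonzero smooth bump function $\gamma\ge0$, supported where $|\omega(0)y|<\pi/2$. For small $\delta_0$ put
\[
f_\e=\gamma(s/\e)\,\chi(|x|/\delta_0)\,\big(1-\chi(|x|/\e^3)\big).
\]
This function vanishes for $|x|\le\e^3$, and $\|f_\e\|_{C^j}\le C_j\e^{-3j}$.

\begin{lemma}\label{obst}
There is $m_*$ with the following property. Let $m\ge m_*$ and $R$ be given, and let $J$ be large. If $\e$ is small and $\lambda(0)=0$, then no $R$-close function satisfies
\begin{equation}\label{pert}
\|S(u)+\delta f_\e u\|\le\e^{m-1},\qquad\text{where }\delta=\e^{m/2}.
\end{equation}
\end{lemma}

\begin{proof}
For large $J$, our hypotheses give $|\lambda(|a|^2)|\le\e^m$ for all $|a|\le2\e^{1/6}$. So $\|S(W_a)\|\le C\e^m$ for all these $a$. Let $E=\partial W_a/\partial\re a$, so that $\|E\|\le C/\e$. A difference quotient with step $\e^{m/2}$ gives $\|S'(W_a)E\|\le C\e^{\nu m/2-2}$.

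Suppose $u$ satisfies \eqref{pert}. By Proposition \ref{key}, $\|u-W_a\|\le C\e^{-2}\delta$ for some $|a|\le\e^{1/6}$. Integrate against $E$ with the measure $\e^{-n}dvol$, for which the support of $E$ has volume at most $\e^{-2}$. As $S'(W_a)$ is symmetric,
\[
\Big|\int S(u)E\Big|\le C\e^{-7}\big(\e^m+\delta\e^{\nu m/2}+\delta^{1+\nu}\big)=o(\delta),
\]
provided $m_*$ is large. Together with \eqref{pert}, this gives $\int f_\e W_aE=o(1)$.

On the other hand, the hole $|\xi|\le2\e^2$ in $f_\e$ contributes only $O(\e^{2N-1})$ to this integral. Hence
\[
\int f_\e W_aE=\frac12\,\frac{\partial}{\partial\re a}\int\gamma(y)\Big(\int W_a^2\sqrt g\,d\xi\Big)dy+O(\e).
\]
Change variables from $\xi$ to $\zeta$. The inner integral becomes a function of $(q,P,a(y))$ with bounded derivatives. At the origin, its derivative in $a(y)$ is that of $2\re a(y)\int w_sZ_s$, up to $o(1)$. The derivatives of $q_I$ and $q_I'$ in $\re a$ are $O(|a|)$. On the support of $\gamma$, the derivative of $a(y)$ is $e^{i\omega(0)y}+o(1)$. Therefore
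\[
\int f_\e W_aE\longrightarrow\Big(\int w_sZ_s\,d\zeta\Big)\Big|_{s=0}\int\gamma(y)\cos(\omega(0)y)\,dy>0,
\]
a contradiction.
\end{proof}

Since $\Theta^J(0,\e)/\e\to\infty$ continuously as $\e\to0$, there are arbitrarily small $\e$ with $\lambda(0)=0$. Put $m_j=m_*+8j$. Choose such values $\e_j$ inductively, so small that Lemma \ref{obst} applies with $m=m_j$ and $R=j$. With $\delta_j=\e_j^{m_j/2}$ and a given $\eta>0$, we also require
\[
\delta_j\|f_{\e_j}\|_{C^j}\le\eta2^{-j},\qquad \delta_j\le2^{-j}\e_{j-1}^{m_{j-1}},\qquad j\exp\Big(-\frac{\e_{j-1}^3}{j\e_j}\Big)\le\e_j^{m_j}.
\]
Then $\widetilde V=V+\sum_j\delta_jf_{\e_j}$ is smooth and arbitrarily close to $V$. It has the same Taylor series as $V$ along $K$.

Suppose $u_j$ is a layer for $\widetilde V$ along a subsequence. If it is regular, it is $j$-close for large $j$. If $H$ vanishes nowhere and $\sigma\ne\frac12$, the same follows from Lemma \ref{close}. With $S$ still referring to $V$, we have
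\[
S(u_j)+\delta_jf_{\e_j}u_j=-\sum_{i\ne j}\delta_if_{\e_i}u_j .
\]
The terms with $i>j$ add up to $O(\e_j^{m_j})$. Those with $i<j$ are supported in $|x|\ge\e_{j-1}^3$, where $u_j\le\e_j^{m_j}$ for large $j$, by \eqref{conc}. So \eqref{pert} holds, which contradicts Lemma \ref{obst}. \qed

\subsection{Proof of Theorem \ref{D}}

\begin{lemma}\label{iso}
Let $k=1$ and $\tau=0$, and suppose $\mu|q_1|$ is not constant on $K$. Then some potential with the same $2$-jet as $V$ along $K$ has $\partial_I\Theta\equiv0$.
\end{lemma}

\begin{proof}
We must remove from $\mathcal A$ all monomials $I^i\e^{l-i}$ with $2\le i\le l$. Those with $l-i$ odd are absent by parity, and $I^2$ is absent because $\tau=0$. Suppose all those of degree less than $l$ have been removed, where $l\ge3$. Add $F=c(s)(x\cdot q_1)^l$ to $V$. By \eqref{jet}, the terms of lower degree do not change. For even $l-i$, the coefficient of $I^i\e^{l-i}$ changes by a positive constant times
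\[
\int_0^\ell c(s)\,V^{\sigma-1}\Big(\frac{|q_1|}\mu\Big)^l(\mu|q_1|)^i\,ds .
\]
The weights corresponding to different $i$ are linearly independent, since $\mu|q_1|$ is not constant. So a smooth $c$ cancels all these coefficients at once. Borel's lemma provides a positive potential with the resulting Taylor series.
\end{proof}

{\bf Proof of (i).} Let $K$ be the unit circle, and let $e_1$ be its inner normal. Take $V=1$ and $\nabla^NV=e_1/\sigma$ on $K$, and $V$ constant far from $K$. By choosing the normal Hessian of $V$ we can arrange that
\[
\cJ=-\frac{d^2}{ds^2}+\operatorname{diag}\big(b(s)+\theta,1,\dots,1\big),\qquad b(s)=\beta(\cos s-\cos2s),
\]
with $\beta>0$ small. Let $\Lambda_i,\psi_i$ be the eigenvalues and eigenfunctions of $-d^2/ds^2+b$. By first order perturbation theory, $\Lambda_1=1-\beta/2+O(\beta^2)$ is simple and $\psi_1=\cos s+O(\beta)$. Then
\[
\Lambda_1\int\psi_1=\int b\psi_1=\pi\beta+O(\beta^2)\ne0 ,
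\]
and also $\int\psi_0\ne0$.

The field $\cX$ is a nonzero constant multiple of $e_1$. For $\theta\in(-\Lambda_1,-\Lambda_0)$ the operator $\cJ$ is invertible, and $\int\cX\cdot\cJ^{-1}\cX$ runs from $+\infty$ to $-\infty$. So $\tau=0$ for some $\theta$, whatever the value of $\omega_1$. As $b$ is not constant, neither is $|q_1|$. Lemma \ref{iso} and Theorem \ref{C} now give (i).

{\bf Proof of (ii).} We use the following result of \cite{Cl}. \emph{A bounded positive solution of $\Delta u-u+u^3=0$ in $\R^2$ which tends to $0$ as $|\xi|\to\infty$, uniformly in $y$, is a translate of the radial ground state, a translate of the one-dimensional ground state, or periodic in $y$.}

Let $u_j$ satisfy \eqref{conc} along a subsequence. By Lemma \ref{vir}, every blow-up limit at a point of $K$ has $u_y\in L^2(\R^2)$. It is therefore zero, a translate of the radial ground state, or a translate of $w_s$. The corresponding values of $T$ are $0$, $0$ and $\varrho_0V^\sigma$. Since $T$ is continuous in $y$, along a further subsequence either all limits are translates of $w_s$, or none is. The first case is excluded by (i).

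In the second case, split $K$ into cells, and let $n_j\ge1$ be the number of cells on which $u_j^2$ exceeds $V_1/4$ somewhere. By compactness, each of them contributes at least $c>0$ to $\iint u_y^2$. Multiplying the equation by $(A+|\xi|^2)u_j$, with $A$ a large constant, gives $\mathcal M\le Cn_j$. Lemma \ref{vir} then yields $cn_j\le C\e_jn_j$, which is impossible.

{\bf Proof of (iii).} Place the example of (i) in a large flat torus $M_1$. The proof of (i) applies unchanged, which settles $k=1$. For $k\ge2$ multiply both $M_1$ and the circle by $(\R/2\pi\theta\mathbb Z)^{k-1}$, where $\theta\in[1,2]$, and let the potential be independent of the new variables. The product $K$ is stationary, and it is non-degenerate for all but countably many $\theta$.

By uniqueness, $W$ does not depend on the new variables. Fix $J$ large. On the Fourier mode $\eta\in\mathbb Z^{k-1}$ we have $L=L_1+\e^2|\eta|^2\theta^{-2}$, where $L_1$ is the operator on $M_1$. Only $O(\e^{-n})$ pairs consisting of an eigenvalue of $L_1$ and a mode $\eta\ne0$ can give a small eigenvalue of $L$. Each pair gives an eigenvalue in $[-\e^{n+3},\e^{n+3}]$ only for a set of $\theta$ of measure $O(\e^{n+1})$.

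We may assume $\sum\e_j<\infty$. By the Borel--Cantelli lemma we can fix $\theta$ so that, for $\e=\e_j$ and $j$ large,
\[
\|L\phi\|_2\ge\e^{n+3}\|\phi\|_2
\]
whenever $\phi$ has mean zero in the new variables. If $u_j$ is a regular layer along a subsequence, then $\|S'(u_j)-L\|=o(\e_j^{n+3})$. The derivatives of $u_j$ in the new variables have mean zero and lie in the kernel of $S'(u_j)$, so they vanish. Thus $u_j$ descends to a layer on $M_1$, contrary to (i). \qed

\end{document}
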